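\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\TO}{\widetilde{O}}
\newcommand{\HO}{\widehat{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Shortcutting any random walk in subpolynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every random walk can be shortcut at almost no cost. Given a Markov chain with $m$ transitions and polynomially bounded absorption time, we build in time $m^{1+o(1)}$ a data structure that, for any starting state, samples the place where the walk is absorbed in expected time $m^{o(1)}$. With high probability over the preprocessing, the samples are exact and independent, no matter how many are drawn. On an undirected graph we can also sample, within the same bounds, the position of the walk after any prescribed polynomial number of steps.

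As a consequence, we generate in almost-linear time the whole sequence of first visits of a walk that covers an undirected graph, with their edges and times. This answers a question raised by Kelner and M\k{a}dry in their work on random spanning trees. The proofs rest on a structural fact: every chain can be covered by much smaller sets, so that polylogarithmically many moves between these sets have a transition matrix that is very close to one of low rank.
\end{abstract}

\section{Introduction}

This paper gives an algorithm for finding out where a random walk ends without simulating it. The task arises whenever a walk is long and only a small part of it is needed. A classical example is the generation of random spanning trees, through the following theorem of Aldous \cite{Ald} and Broder \cite{Bro}.

\begin{theorem}\label{thm:ab}
Run a random walk on a connected undirected graph until it has seen all the vertices. The edges by which it enters new vertices form a uniformly random spanning tree.
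\end{theorem}

On a graph with $n$ vertices and $m$ edges the walk may take $\Theta(mn)$ steps, of which only $n-1$ are used. Kelner and M\k{a}dry \cite{KM} proposed to \emph{shortcut} it: when the walk enters a region that it has already explored, one samples directly the edge by which it will leave. This gave a running time of about $m\sqrt n$. M\k{a}dry, Straszak and Tarnawski \cite{MST} improved it to about $m^{4/3}$, and Schild \cite{Sch} reached $m^{1+o(1)}$ by alternating shortcuts with conditioning on parts of the tree. Anari, Liu, Oveis Gharan, Vinzant and Vuong \cite{ALOVV} then obtained nearly linear time with a Markov chain on trees, which does not walk on the graph at all.

These results give fast algorithms for trees, but they do so by working around the cost of shortcutting. For a region with $m$ edges and $b$ exits, one can tabulate all exit probabilities with $b$ linear system solves, which takes time about $mb$ \cite{KM}. One can instead spend time about $m$ on every single sample \cite{Sch}. Tabulating only for a set of landmark vertices trades one cost against the other, but both overheads remain polynomial. Precomputed walks \cite{DGP,DGGP} do not help in the long run, since each gives only one independent sample. Kelner and M\k{a}dry identified the exit probabilities as their bottleneck \cite[Section 4]{KM}. They also asked whether the first visits of a walk can be generated without going through the steps between them \cite[Section 1.2]{KM}.

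Our main result removes the bottleneck, for all Markov chains, reversible or not. Given parameters $T\ge1$ and $\delta\in(0,1/2]$, put $\Lambda=\log_2(mT/\delta)$, and let $\HO(\cdot)$ hide factors of the form
\[
\Lambda^{O(1)}\,2^{O(\sqrt{\log m\,\log\Lambda})}.
\]
These are $m^{o(1)}$ when $T$ and $1/\delta$ are polynomial in $m$, and indeed whenever $\Lambda=m^{o(1)}$.

\begin{theorem}\label{thm:main}
Consider a Markov chain with $m$ transitions that is absorbed, from every state, within $T$ steps in expectation. In time $\HO(m)$ we can build a data structure that has the following property with probability at least $1-\delta$. Given any state $x$, it returns in expected time $\HO(1)$ the transition by which a walk from $x$ is absorbed. Each answer has exactly the right distribution, conditioned on all earlier queries and answers.
\end{theorem}

Both bounds are optimal up to the subpolynomial factor. Note that the matrix of absorption probabilities can have $\Theta(m^2)$ nonzero entries and nearly full rank, so it cannot be written down in this time.

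For walks on undirected graphs we can control the number of steps as well.

\begin{theorem}\label{thm:time}
Let $G$ be a connected undirected graph with $m$ edges and weights in $[1,T]$. In time $\HO(m)$ we can build a data structure that, with probability at least $1-\delta$, does the following. Given any vertex $x$ and any integer $0\le t\le T$, it samples in expected time $\HO(1)$ the position of the random walk from $x$ after $t$ steps. The samples are exact and independent.
\end{theorem}

Our last theorem answers the question about first visits.

\begin{theorem}\label{thm:cover}
Let $G$ be as in Theorem \ref{thm:time}, with $n$ vertices. After preprocessing that takes time $\HO(m)$ and succeeds with probability at least $1-\delta$, we can generate the following in expected time $\HO(n)$, from any starting vertex and as often as we like: the vertices in the order in which a random walk first visits them, with the edge and the time of each first visit. The output has exactly the right distribution.
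\end{theorem}

Theorem \ref{thm:cover} does not improve on \cite{ALOVV} if a tree is all that is wanted. It recovers the almost-linear bound of \cite{Sch} by shortcutting alone, and it produces the order and the times, which neither of those algorithms does. In particular, it samples the cover time of any graph in almost-linear time.

Theorems \ref{thm:main} and \ref{thm:time} have uses that are unrelated to trees. Personalized PageRank with teleport probability $\alpha$ is the absorption distribution of a chain with $T=1/\alpha$. So for any $\alpha\ge m^{-O(1)}$ it can be sampled, from any source in any directed graph, in time $m^{o(1)}$ rather than $1/\alpha$. Likewise, suppose that boundary values in $[0,1]$ are supplied only after the preprocessing. Their harmonic extension can be estimated at any state, to additive error $\eps$, from $O(\eps^{-2})$ samples. Earlier fast local algorithms for such quantities need the walks to be short or rapidly mixing. This is so for the local access to walks of Biswas, Pyne and Rubinfeld \cite{BPR}, which uses no preprocessing, and for the dynamic algorithms of Peng, Sachdeva, Yang and Zhao on expanders \cite{PSYZ}. Quantum fast-forwarding \cite{AS} also uses no preprocessing, and it gains a quadratic factor in $t$.

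\subsection{Chains, exits and the model of computation}

A \emph{chain} consists of a finite set $V$ of states and $m\ge2$ arcs. Every arc has a positive probability and a tail in $V$, and the probabilities at each tail sum to $1$. The head of an arc may lie outside $V$, in which case the arc absorbs the walk. We allow parallel arcs but no loops; removing loops and renormalizing does not affect absorption.

For $A\subseteq V$, let $\vol(A)$ be the number of arcs with tail in $A$, and let $P_A$ be the transition matrix restricted to $A$. An \emph{exit arc} of $A$ has its tail in $A$ and its head outside. By the assumption on $T$, the row sums of $(I-P_A)^{-1}$ are at most $T$. The chain is \emph{reversible} if there is a given function $\pi:V\to[1,T]$ with $\pi(x)P_V(x,y)=\pi(y)P_V(y,x)$.

We count operations on real numbers, including elementary functions and the drawing of uniform and Gaussian variables, at unit cost. The notation $\TO(\cdot)$ hides factors $\Lambda^{O(1)}$. An error is \emph{negligible} if it is at most $2^{-c\Lambda}$, and an event holds \emph{with high probability} if its complement has negligible probability. Here $c$ is a constant that we may choose as large as we like, at the price of constant factors inside $\TO(\cdot)$. We use linear system solvers as black boxes.

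\begin{fact}[\cite{CKPPSV,CKKPPRS}; see also \cite{AJSS}]\label{fa:solver}
Let $P$ be a substochastic matrix with at most $a\le m$ rows and nonzero entries, such that the row sums of $(I-P)^{-1}$ are at most $T$. With high probability, we can apply $(I-P)^{-1}$ or its transpose to a unit vector, with negligible error, in time $\TO(a)$.
\end{fact}

By Spielman and Teng \cite{ST}, the same bound holds for symmetric diagonally dominant systems whose eigenvalues lie between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$.

\subsection{The idea of the algorithm}

Suppose that we want to sample the exit from a set $A$. Assign to every $x\in A$ a set $B(x)\ni x$ that is smaller than $A$ by a factor $\gamma$, and assume recursively that we can sample the exit from each of these sets. We can then simulate the walk by \emph{hops}: from $x$, go directly to the first state outside $B(x)$. Let $K$ be the transition matrix of one hop. The walk may need a great many hops to leave $A$, so this alone gains nothing.

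The heart of the paper is that the sets can be chosen, with small overlap, so that $K^N$ is negligibly far from a matrix of rank $\TO(\gamma)$ already for $N=\TO(1)$. We therefore simulate only $N$ hops. If the walk has left $A$ by then, we are done. If not, we discard the position that we reached and sample the exit afresh, conditioned only on the walk surviving $N$ hops. These conditional distributions are the normalized rows of an almost low-rank matrix, which we can find with $\TO(\gamma)$ linear system solves. Each level of the recursion thus loses a factor $\TO(1)$ and shrinks the sets by a factor $\gamma$.

To choose the sets, we attach random clocks to the walk, and ask where the walk is when a clock first rings. The probability that it is then in a given set is a martingale along the walk. If the answer is concentrated in a small part of $A$, then a level set of such a martingale serves as $B(x)$, and the downcrossing inequality bounds the number of hops between rings. If the answer is spread out, we give $x$ a clock that is twice as fast and try again. A clock thus runs only at states where it is slow enough to spread the walk, and repeated spreading forces low rank.

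That a spreading condition leads to approximately finite rank goes back to Doeblin and to Yosida and Kakutani \cite{YK}. Jumping to the exit once a walk has forgotten its start is also the basis of accelerated molecular dynamics \cite{LLLP}, where metastable regions are assumed to be given. What is new here is that suitable sets exist in every chain and can be found quickly.

\subsection{Organization}

Section \ref{sec:structure} defines the covers that we use and proves the low-rank property. Section \ref{sec:algorithm} builds the data structure, constructs the covers, and proves Theorem \ref{thm:main}. Section \ref{sec:time} refines the data structure so that it keeps track of time, which gives Theorem \ref{thm:time}. Section \ref{sec:first} proves Theorem \ref{thm:cover}.

\section{The structure of the hopping walk}\label{sec:structure}

Fix a nonempty set $A\subseteq V$ and a parameter $2\le\gamma\le2^{\Lambda+1}$. Put $a=\vol(A)$ and $\Gamma=24\gamma$. In this section the walk runs in continuous time, making its steps at rate $1$, and it stops when it leaves $A$. This does not change the sequence of states that it visits.

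\subsection{Clocks and $\gamma$-covers}

Let $J=\lceil\log_2(2T)\rceil$ and $q_j=2^{j-J}$, so that $q_0\le 1/(2T)$ and $q_J=1$. Given sets
\[
A=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_{J+1},
\]
we equip the walk with independent clocks $0,\dots,J$. Clock $j$ rings at rate $q_j$ while the walk is in $Z_j$, and is silent otherwise. The clocks do not affect the walk.

Let $\Phi_j(x,z)$ be the probability that, for a walk started at $x$, clock $j$ rings and its first ring occurs at the state $z$. If $D_j$ is the diagonal matrix with entries $q_j$ on $Z_j$ and $0$ elsewhere, then
\begin{equation}\label{eq:phi}
\Phi_j=(I-P_A+D_j)^{-1}D_j .
\end{equation}
The average row
\[
\nu_j(z)=\frac1a\sum_{x\in A}\vol(\{x\})\,\Phi_j(x,z)
\]
is a measure of total mass at most $1$. A \emph{test function} of level $j$ is a function $\phi=\Phi_jc$ with $c\ge0$. We set $\phi=0$ outside $A$.

\begin{definition}\label{def:cover}
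A \emph{$\gamma$-cover} of $A$ consists of sets $Z_j$ as above, a finite family $\mathcal F_j$ of test functions for each level $0\le j\le J$, a set $B_\phi$ with $\{\phi\ge1/2\}\subseteq B_\phi\subseteq\{\phi\ge1/4\}$ for each of these functions, and a set $B(x)$ for each $x\in A$. We require the following, for some $\kappa=O(\Lambda^3)$.
\begin{enumerate}
\item For every $x\in A$ and every $j$, we have $\sum_{\phi\in\mathcal F_j}\min\{\phi(x),1\}\le\kappa$.
\item If $x\in Z_j\setminus Z_{j+1}$, then $B(x)=B_\phi$ for some $\phi\in\mathcal F_j$ with $\phi(x)\ge3/4$ and $\vol(B_\phi)\le a/\gamma$. If $x\in Z_{J+1}$, then $B(x)=\{x\}$.
\item If $x\in Z_{j+1}$, then $\sum_z\big(\Phi_j(x,z)-\Gamma\nu_j(z)\big)^+\le1/4$.
\end{enumerate}
\end{definition}

Let $\mathcal B=\{B(x):x\in A\}$. By the first two conditions, $x\in B(x)$, and every state lies in at most
\[
\beta=4\kappa(J+1)+1=\TO(1)
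\]
sets of $\mathcal B$. We shall construct a $\gamma$-cover in Lemma \ref{lem:find}. For the rest of this section we fix one.

\subsection{Hops and rings}

We cut the walk into \emph{hops}. A hop that starts at $x$ lasts until the walk leaves $B(x)$, and the next hop starts where it ends. For $B\in\mathcal B$, $z\in B$ and $y\in A$, let $H_B(z,y)$ be the probability that $y$ is the first state outside $B$ on a walk from $z$. The substochastic matrix
\[
K(x,y)=H_{B(x)}(x,y)\qquad(x,y\in A)
\]
describes one hop that ends inside $A$. A hop has \emph{level} $j$ if it starts in $Z_j\setminus Z_{j+1}$.

We first show that the walk cannot make many hops while the clocks stay silent.

\begin{lemma}\label{lem:hops}
Let $L\ge1$, and let $\sigma\le\infty$ be the first time at which some clock has rung $L$ times. From any start, the expected number of hops completed before $\sigma$ is at most $L\big((J+1)(4\kappa+1)+2\big)$.
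\end{lemma}

\begin{proof}
Fix $j$, and consider the walk from time $0$, or from a ring of clock $j$, up to the next ring of clock $j$. Let $x$ be its state at the beginning of this interval. For $\phi=\Phi_jc\in\mathcal F_j$, consider the random variable that equals $c(z)$ if the next ring occurs at $z$, and $0$ if there is no further ring. Its conditional expectation, given the past, is a nonnegative martingale. Until the ring, this martingale equals the value of $\phi$ at the current state.

A hop of level $j$ that uses $B_\phi$ starts where $\phi\ge3/4$ and ends where $\phi<1/2$. If the hop lies within our interval, it is therefore a downcrossing of $[1/2,3/4]$. By Doob's inequality, a nonnegative martingale that starts at $M_0$ makes at most $4\min\{M_0,3/4\}$ such downcrossings in expectation. Summing over $\mathcal F_j$ and using the first condition of Definition \ref{def:cover}, we find that the interval contains at most $4\kappa$ hops of level $j$ in expectation. Each ring falls inside at most one hop. So at most $L(4\kappa+1)$ hops of level $j$ are completed, in expectation, before the $L$-th ring of clock $j$.

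The remaining hops start in $Z_{J+1}\subseteq Z_J$ and consist of one holding period. Since $q_J=1$, each of them contains a ring of clock $J$ with conditional probability $1/2$. In expectation at most $2L$ of them begin before the $L$-th ring of that clock.
\end{proof}

Next we show that each ring has a good chance of spreading the walk.

\begin{lemma}\label{lem:rings}
For every $0\le j\le J$ there is a measure $\mu_j$ on $A$, of total mass at most $2\Gamma$, such that
\[
\sum_z\big(\Phi_j(x,z)-\mu_j(z)\big)^+\le1/2\qquad\text{for all }x\in Z_j .
\]
\end{lemma}

\begin{proof}
Clock $0$ rings at all with probability at most $q_0T\le1/2$, so we can take $\mu_0=0$.

For $j\ge1$, let $\Phi'$ be the first-ring matrix of a clock that rings at rate $q_{j-1}$ on $Z_j$. We can realize such a clock in two ways. The first is to keep each ring of clock $j$ with probability $1/2$, which shows that $\Phi_j\le2\Phi'$ entrywise. The second is to keep those rings of clock $j-1$ that occur in $Z_j$. This shows that $\Phi'=\Phi_{j-1}S$, where $S$ is the substochastic matrix whose row $z$ is the point mass at $z$ if $z\in Z_j$, and is $\Phi'(z,\cdot)$ otherwise.

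For $x\in Z_j$, the third condition of Definition \ref{def:cover} gives $\Phi_{j-1}(x,\cdot)\le\Gamma\nu_{j-1}+\xi$, where $\xi$ is a measure of mass at most $1/4$. Hence $\Phi_j(x,\cdot)\le2\Gamma\nu_{j-1}S+2\xi S$, and we can take $\mu_j=2\Gamma\nu_{j-1}S$.
\end{proof}

Together, the two lemmas show that a few hops spread the walk.

\begin{lemma}\label{lem:spread}
There are an integer $N_0=\TO(1)$ and a measure $\mu$ on $A$, of total mass $\TO(\gamma)$, such that
\[
\sum_y\big(K^{N_0}(x,y)-\mu(y)\big)^+\le1/2\qquad\text{for all }x\in A .
\]
\end{lemma}

\begin{proof}
Take $L=\lceil\log_2(J+1)\rceil+3$, and let $N_0$ be four times the bound of Lemma \ref{lem:hops}, rounded up. Start the walk at $x$. Let $\mathcal E_1$ be the event that $N_0$ hops are completed before $\sigma$. By Markov's inequality, $\Pr[\mathcal E_1]\le1/4$.

Consider the $i$-th ring of clock $j$, for $i\ge2$. If it occurs at $z$ and the previous ring of that clock occurred at $z'$, we declare it \emph{flat} with probability $\min\{1,\mu_j(z)/\Phi_j(z',z)\}$, using an independent coin. Condition on everything up to the previous ring, and note that $z'\in Z_j$. The probability that the $i$-th ring occurs at $z$ and is flat is at most $\mu_j(z)$. By Lemma \ref{lem:rings}, the probability that it occurs and is not flat is at most $1/2$. Let $\mathcal E_2$ be the event that some clock rings $L$ times and none of its rings $2,\dots,L$ is flat. Then $\Pr[\mathcal E_2]\le(J+1)2^{-(L-1)}\le1/4$.

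Suppose that the walk makes $N_0$ hops and that neither event occurs. Then for some $j$ and some $2\le i\le L$, the $i$-th ring of clock $j$ is flat and falls within the first $N_0$ hops. Condition on everything up to this ring. The walk is at some state $z$, the current hop uses some $B\in\mathcal B$ containing $z$, and some number $0\le s<N_0$ of the first $N_0$ hops have yet to begin. By the strong Markov property, hop number $N_0$ ends at $y\in A$ with probability $(H_BK^s)(z,y)$.

We bound this probability by its sum over all possible $B$ and $s$, and then sum over $i$, $j$ and $z$. The result is that the part of $K^{N_0}(x,y)$ that comes from outside $\mathcal E_1\cup\mathcal E_2$ is at most
\[
\mu(y):=L\sum_{j=0}^J\ \sum_{z\in A}\mu_j(z)\sum_{B\in\mathcal B:\,z\in B}\ \sum_{s=0}^{N_0-1}(H_BK^s)(z,y).
\]
This measure does not depend on $x$, and its total mass is at most $L(J+1)\cdot2\Gamma\cdot\beta N_0=\TO(\gamma)$. The rest of the row $K^{N_0}(x,\cdot)$ has mass at most $\Pr[\mathcal E_1\cup\mathcal E_2]\le1/2$.
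\end{proof}

\subsection{From spreading to low rank}

We state the next lemma for complex matrices, as we shall need them in Section \ref{sec:time}.

\begin{lemma}\label{lem:rank}
For every constant $c$ there are integers $N=\TO(1)$ and $r=\TO(\gamma)$ with the following property. If $K'$ is a complex matrix with $|K'(x,y)|\le K(x,y)$ for all $x,y$, then $(K')^N$ is within $2^{-c\Lambda}$, in spectral norm, of a matrix of rank at most $r$.
\end{lemma}

\begin{proof}
Let $S=(K')^{N_0}$, so that $|S|\le K^{N_0}$ entrywise. Take $\mu$ from Lemma \ref{lem:spread} and add $1/a$ to each of its entries. Call its total mass $\theta$, so that $\theta=\TO(\gamma)$. We can write $S=U+R$, where $|U(x,y)|\le\mu(y)$, the rows of $|U|$ sum to at most $1$, and the rows of $|R|$ sum to at most $1/2$. Define
\[
\bar\mu=\sum_{i\ge0}\mu|R|^i .
\]
Then $\bar\mu\ge\mu$, the mass of $\bar\mu$ is at most $2\theta$, and $\bar\mu|R|\le\bar\mu$. We regard our matrices as operators on $L^2(\bar\mu)$.

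By the Cauchy--Schwarz inequality,
\[
\|Rf\|^2\le\frac12\sum_{x,y}\bar\mu(x)|R(x,y)|\,|f(y)|^2\le\frac12\|f\|^2 .
\]
The squared Hilbert--Schmidt norm of $U$ is
\[
\sum_{x,y}\bar\mu(x)\frac{|U(x,y)|^2}{\bar\mu(y)}\le\sum_{x,y}\bar\mu(x)|U(x,y)|\le2\theta .
\]
Truncating the singular value decomposition of $U$, we get $U_0$ of rank at most $\lceil250\theta\rceil$ with $\|U-U_0\|\le\sqrt{2/250}$. Hence $\|S-U_0\|\le\sqrt{1/2}+\sqrt{2/250}<4/5$.

For any $\ell\ge1$, the matrix
\[
S^\ell-(S-U_0)^\ell=\sum_{i=0}^{\ell-1}S^i\,U_0\,(S-U_0)^{\ell-1-i}
\]
has rank at most $\ell\lceil250\theta\rceil$, and it is within $(4/5)^\ell$ of $S^\ell$ on $L^2(\bar\mu)$. Since $1/a\le\bar\mu\le2\theta$, passing to the ordinary spectral norm loses a factor of at most $\sqrt{2\theta a}=2^{O(\Lambda)}$. It remains to take a large enough $\ell=O(\Lambda)$ and put $N=N_0\ell$.
\end{proof}

\section{The data structure}\label{sec:algorithm}

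We define a data structure for every set $A$ by recursion. If $A$ is a single state, it samples one of the outgoing arcs by binary search. Otherwise it consists of a $\gamma$-cover of $A$, a data structure for each set in $\mathcal B$, and a table that we now describe.

Number the exit arcs of $A$ as $e_1,\dots,e_b$, where $b\le a$. Let $E(y,i)$ be the probability of $e_i$ if $y$ is its tail, and $0$ otherwise. Let $\Sigma$ denote the matrix, of the appropriate size, that replaces a row vector by its prefix sums. With $N$ from Lemma \ref{lem:rank}, put
\[
W=K^N(I-P_A)^{-1}E\,\Sigma .
\]
Thus $W(x,i)$ is the probability that a walk from $x$ makes $N$ hops that end inside $A$ and later leaves $A$ by one of $e_1,\dots,e_i$. The table is an approximation to $W$. A query at $x$ is answered as follows.

\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
\begin{enumerate}
\item Set $y=x$ and repeat the following $N$ times. Query the data structure of $B(y)$ at $y$. If the arc that it returns leaves $A$, return this arc. Otherwise let $y$ be its head.
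\item Return $e_i$ with probability $\big(W(x,i)-W(x,i-1)\big)/W(x,b)$, where $W(x,0)=0$.
\end{enumerate}
\end{minipage}}
\end{center}

The first step returns each arc with the probability that the walk leaves by this arc during its first $N$ hops. The second step is reached with probability $W(x,b)$, so it returns each arc with the probability that the walk leaves by this arc later. The answer therefore has exactly the right distribution. It remains to implement the second step and to find the cover.

\subsection{Computing and using the table}

We compress $W$ with the randomized range finder described by Halko, Martinsson and Tropp \cite{HMT}. We include its short analysis because our matrix--vector products are inexact.

\begin{lemma}\label{lem:table}
Let $W$ be a complex matrix with $O(a)$ rows and columns that is within $\eta$ of a matrix of rank at most $r$. Suppose that $W$ and $W^*$ can be applied to unit vectors with error $\eta$ in time $\TO(a)$. With high probability, in time $\TO(ar^2)$, we can find a table from which any entry of $W$ can be computed in time $\TO(r)$ with error $\TO(\eta\sqrt{ar})$.
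\end{lemma}

\begin{proof}
Let $W_0$ be the low-rank approximation, and let the columns of $V_0$ be an orthonormal basis of the range of $W_0^*$. Draw a complex Gaussian matrix $\Omega$ with $4r+O(\Lambda)$ columns. The matrix $V_0^*\Omega$ is Gaussian with at most $r$ rows. So with high probability its smallest singular value is at least $1$, and $\|\Omega\|_F=\TO(\sqrt{ar})$.

Compute an approximation $Y_0$ to $W\Omega$, column by column. Then $\|Y_0-W_0\Omega\|\le2\eta\|\Omega\|_F$. Since $W_0=W_0\Omega(V_0^*\Omega)^+V_0^*$, the matrix $W$ is within $\eta+2\eta\|\Omega\|_F$ of $Y_0(V_0^*\Omega)^+V_0^*$, whose columns lie in the range of $Y_0$. If the columns of $Y$ are an orthonormal basis of this range, then $\|W-YY^*W\|$ obeys the same bound. We store $Y$ and an approximation to $Y^*W$, which we obtain by applying $W^*$ to the columns of $Y$.
\end{proof}

To apply $K$ or its transpose to a vector, we solve one system with the matrix $I-P_B$, or its transpose, for each $B\in\mathcal B$. The total volume of these sets is at most $\beta a$, so by Fact \ref{fa:solver} this takes time $\TO(a)$. Since $K$ is substochastic, the errors in $N$ successive applications only add up. Hence $W$ and $W^*$ can be applied with negligible error in time $\TO(a)$.

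The entries of $(I-P_A)^{-1}E\Sigma$ are probabilities, so by Lemma \ref{lem:rank} the matrix $W$ is negligibly far from rank $\TO(\gamma)$. By Lemma \ref{lem:table}, after time $\TO(a\gamma^2)$ we can compute any entry of $W$ in time $\TO(\gamma)$, with error at most
\[
\eps=(mT)^{-5}.
\]
This is enough for exact sampling.

\begin{lemma}\label{lem:exact}
Let $0=F_0\le F_1\le\dots\le F_b=p$, with $p>0$. Suppose that we can approximate any $F_i$ to within $O(\eps)$, and that we can compute all of them exactly in time $t^*$. Then we can sample $i$ with probability exactly $(F_i-F_{i-1})/p$, using $O(\log(b+1))$ approximate values and further expected time $O(b\eps t^*/p)$.
\end{lemma}

\begin{proof}
Draw $u$ uniformly from $[0,1)$, and find by binary search the index $i$ with $F_{i-1}\le uF_b<F_i$. The approximations decide each comparison unless $|F_i-uF_b|=O(\eps)$ for the index being tested. If that happens we compute the exact values. For each $i$ it happens with probability $O(\eps/p)$.
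\end{proof}

In our case $p=W(x,b)$, and Gaussian elimination gives $t^*=O(Na^4)$. The second step of a query is reached with probability $p$. The exact computation therefore contributes only $O(b\eps Na^4)=O(N)$ to the expected time of the query.

\subsection{Finding a $\gamma$-cover quickly}

\begin{lemma}\label{lem:find}
With high probability, we can find the sets $B(x)$ of a $\gamma$-cover of $A$ in time $\TO(a\gamma)$.
\end{lemma}

\begin{proof}
We treat the levels $j=0,\dots,J$ in turn. At level $j$ the set $Z_j$ is known, and it determines $\Phi=\Phi_j$ and $\nu=\nu_j$. Let $I_0=\lceil\log_2(8a)\rceil$, and let $g=\lceil C\Gamma\Lambda^2\rceil$ for a large constant $C$. For each $p\in\{1,2^{-1},\dots,2^{-I_0}\}$ we draw $g$ independent random sets $S\subseteq A$, each containing every state independently with probability $p/\Gamma$. For each of them we put into $\mathcal F_j$ the test function
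\[
\phi=\frac1p\,\Phi\one_S .
\]
By \eqref{eq:phi} and Fact \ref{fa:solver}, applied to $(I+D_j)^{-1}P_A$, we can compute $\tilde\phi$ with $|\tilde\phi-\phi|\le1/8$ in time $\TO(a)$. Let $B_\phi=\{\tilde\phi\ge3/8\}$, which lies between $\{\phi\ge1/2\}$ and $\{\phi\ge1/4\}$.

Say that $\phi$ \emph{serves} $x\in Z_j$ if $\tilde\phi(x)\ge7/8$ and $\vol(B_\phi)\le a/\gamma$. If some function serves $x$, we choose one and set $B(x)=B_\phi$. The states of $Z_j$ that are not served form $Z_{j+1}$. After the last level we set $B(x)=\{x\}$ on $Z_{J+1}$. The second condition of Definition \ref{def:cover} and the time bound are now immediate.

For the first condition, note that each $\phi(x)$ has expectation at most $1/\Gamma$. So $\sum_\phi\min\{\phi(x),1\}$ is a sum of independent variables in $[0,1]$, and its mean is at most $(I_0+1)g/\Gamma=O(\Lambda^3)$. A Chernoff bound shows that with high probability it is $O(\Lambda^3)$ for every $x$.

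For the third condition, suppose that $x\in Z_j$ has $\sum_z(\Phi(x,z)-\Gamma\nu(z))^+>1/4$. We must show that $x$ is served with high probability. The entries of $\Phi(x,\cdot)$ that are smaller than $2^{-I_0}$ sum to at most $1/8$. So for one of our values of $p$, the set
\[
Y=\{z:\ \Phi(x,z)>\Gamma\nu(z),\ \ p\le\Phi(x,z)<2p\}
\]
satisfies $\Phi(x,Y)\ge1/(8(I_0+1))$. It follows that
\[
\frac1{16(I_0+1)}\le p|Y|\le1 .
\]
Consider one of the random sets $S$ drawn for this $p$, and let $z\in Y$. The event $S\cap Y=\{z\}$ has probability at least $(p/\Gamma)(1-p|Y|/\Gamma)\ge p/(2\Gamma)$. Given this event, $\phi(x)\ge1$, and the sum
\[
\sum_{y\in A}\vol(\{y\})\,\phi(y)=\frac ap\,\nu(S)
\]
has expectation at most $(a/p)(\nu(z)+p/\Gamma)\le3a/\Gamma$, because $\nu(z)<2p/\Gamma$. With conditional probability at least $1/2$ the sum is at most $6a/\Gamma$. In that case $\vol(B_\phi)\le24a/\Gamma=a/\gamma$, and $\phi$ serves $x$.

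These events are disjoint for different $z$, so they have total probability at least $p|Y|/(4\Gamma)\ge1/(64(I_0+1)\Gamma)$. With high probability, one of the $g$ independent trials succeeds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We choose $\gamma=2^{\lceil\sqrt{\log_2m\,\log_2\Lambda}\rceil}$ and build the data structure for $A=V$. We give up if some family $\mathcal B$ has total volume greater than promised. A set at depth $i$ of the recursion is either a single state or has volume at most $m/\gamma^i$. The depth is therefore at most
\[
D=1+\frac{\log m}{\log\gamma}\le1+\sqrt{\frac{\log m}{\log\Lambda}} .
\]
The sets at depth $i$ have total volume at most $\beta^im$, and a set of volume $a$ is processed in time $\TO(a\gamma^2)$. The preprocessing thus takes time $\TO(m\beta^D\gamma^2)=\HO(m)$. It relies on $2^{O(\Lambda)}$ events, each of which holds with high probability, so it succeeds with probability at least $1-\delta$.

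Suppose that it has succeeded. A query makes at most $N$ recursive queries and spends further expected time $\TO(\gamma)$. Its expected time is therefore $\TO(N^D\gamma)=\HO(1)$. By induction on the depth and Lemma \ref{lem:exact}, its answer has exactly the right distribution. Queries use fresh randomness and do not modify the data structure, so this remains true conditioned on all earlier queries. \qed

\section{Keeping track of time}\label{sec:time}

We now return to discrete time and prove the following refinement.

\begin{lemma}\label{lem:deadline}
For a reversible chain, the data structure of Theorem \ref{thm:main} can be extended, within the same bounds, to the following queries. Given $x$ and a deadline $0\le\tau\le T$, it reports the time and the arc at which a walk from $x$ is absorbed, if this happens within $\tau$ steps. Otherwise it reports the position of the walk after $\tau$ steps.
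\end{lemma}

We use the same covers as before. A query on $A$ simulates hops by recursive queries, passing down the time that remains. It stops if the walk leaves $A$, or if the deadline arrives before the $N$-th hop has ended. If all $N$ hops end inside $A$ by time $\tau$, it discards what it has seen and samples the outcome conditioned on this event. For a single state, a query makes at most one step.

Let $M_t(x,y)$ be the probability that a walk from $x$ has completed $N$ hops by time $t$, has not left $A$, and is at $y$ at time $t$. The outcomes to be sampled are of two kinds. Leaving by $e_i$ at time $t+1\le\tau$ has probability $(M_tE)(x,i)$, and being at $y\in A$ at time $\tau$ has probability $M_\tau(x,y)$. We order the exits by time, and put the outcomes of the second kind last. Every value of the resulting distribution function is then a sum of two entries of one of the matrices
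\[
W_t=\Big[\ M_t\Sigma\ \Big|\ M_tE\Sigma\ \Big|\ \sum_{s<t}M_sE\one\ \Big],\qquad 0\le t\le T .
\]
All entries of $W_t$ lie in $[0,1]$, and $W_0=0$. There are $O(aT)$ outcomes, and dynamic programming computes their exact probabilities in time $O(Na^3T)$. By Lemma \ref{lem:exact} and the argument for Theorem \ref{thm:main}, it suffices to approximate any entry of any $W_t$ to within $O(\eps)$ in time $\TO(\gamma)$, after preprocessing that takes time $\TO(a\gamma^2)$.

\subsection{Generating functions}

Let $K_\zeta(x,y)$ be the expectation of $\zeta^{\,t}$, where $t$ is the duration of a hop from $x$, on the event that the hop ends at $y\in A$. With $B=B(x)$, the row $K_\zeta(x,\cdot)$ is row $x$ of $\zeta(I-\zeta P_B)^{-1}P_{B,A\setminus B}$, where $P_{B,A\setminus B}$ holds the transitions from $B$ to $A\setminus B$. By the Markov property,
\begin{equation}\label{eq:gf}
\widehat W(\zeta):=\sum_{t\ge0}W_t\zeta^t=K_\zeta^N\,(I-\zeta P_A)^{-1}\Big[\ \Sigma\ \Big|\ E\Sigma\ \Big|\ \frac{\zeta}{1-\zeta}E\one\ \Big].
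\end{equation}
The right-hand side is a rational function of $\zeta$. By reversibility, each $P_B$, and also $P_A$, is self-adjoint on $L^2(\pi)$, with eigenvalues in $[-1,1]$.

We treat the times in each window $2^i\le t<2^{i+1}$ together. Let
\[
Q=3\cdot2^i\le3T,\qquad \varrho=\eps^{1/Q},\qquad \zeta_l=\varrho\,e^{2\pi\mathrm{i}\,l/Q},\qquad f(l)=\widehat W(\zeta_l).
\]
Here and in the exponents below, $\pi$ is the usual constant. Since $\eps\le1/4$, we have $1-\varrho\ge1/Q$. The \emph{offset} of a real number $l$ is its distance from the nearest multiple of $Q/2$.

For $|\zeta|=\varrho$ we have $|K_\zeta|\le K$ entrywise, and the factor that follows $K_\zeta^N$ in \eqref{eq:gf} has norm $2^{O(\Lambda)}$. So by Lemma \ref{lem:rank} we can fix $N=\TO(1)$ such that every $f(l)$ with $l$ an integer is negligibly far from rank $\TO(\gamma)$.

\begin{lemma}\label{lem:complex}
If the integer $l$ has offset $\TO(1)$, then with high probability, after time $\TO(a\gamma^2)$, we can compute any entry of $f(l)$ to within $\eps^2$ in time $\TO(\gamma)$.
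\end{lemma}

\begin{proof}
By Lemma \ref{lem:table} it is enough to solve systems in $I-\zeta P_B$ in time $\TO(\vol(B))$, for $\zeta=\zeta_l$ and any $B\subseteq A$. Adjoint systems reduce to these by reversibility and complex conjugation.

Let $s\in\{1,-1\}$ satisfy $s\operatorname{Re}\zeta\ge0$. We precondition with $I-s\varrho P_B$, which becomes symmetric and diagonally dominant when its rows are multiplied by the weights $\pi(x)$. The preconditioned operator is normal on $L^2(\pi)$, and its eigenvalues are $(1-\zeta\lambda)/(1-s\varrho\lambda)$ with $\lambda\in[-1,1]$. Their real parts are at least $1$ if $s\lambda\ge0$, and at least $1/2$ otherwise. Their moduli are at most
\[
\theta=1+\frac{|\zeta-s\varrho|}{1-\varrho}=\TO(1),
\]
by the bound on the offset. Richardson iteration with step $1/(2\theta^2)$ therefore multiplies the squared error by at most $1-1/(4\theta^2)$ in each round. After $\TO(1)$ calls to the solver of \cite{ST}, the error is negligible.
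\end{proof}

\subsection{Recovering $W_t$ from a few frequencies}

We invert the generating function by Euler summation, in the manner of Abate and Whitt \cite{AW}.

\begin{lemma}\label{lem:invert}
There is an integer $k=\TO(1)$ with the following property. For every $t$ in the window, $W_t$ is entrywise within $3\eps$ of a linear combination of the matrices $f(l)$ with $0\le l<Q$ and offset at most $5k$. The coefficients can be computed in time $\TO(1)$, and their absolute values sum to at most $1/\eps$.
\end{lemma}

\begin{proof}
Let $\omega=e^{-2\pi\mathrm{i}\,t/Q}$. Since $1/3\le t/Q<2/3$, we have $|1+\omega|\le1$. By orthogonality of characters,
\begin{equation}\label{eq:alias}
\frac{\varrho^{-t}}Q\sum_{l=0}^{Q-1}\omega^lf(l)=\sum_{j\ge0}\eps^jW_{t+jQ},
\end{equation}
and the right-hand side is entrywise within $2\eps$ of $W_t$.

Define $(\mathcal Af)(l)=\frac12\big(f(l)+\omega f(l+1)\big)$. Both $f(l)$ and $\omega^l$ have period $Q$, so the left-hand side of \eqref{eq:alias} does not change when $f$ is replaced by $\mathcal A^kf$. We claim that for a suitable $k$, the entries of $(\mathcal A^kf)(l)$ are at most $\eps^2$ in modulus whenever $l$ has offset greater than $4k$. The lemma follows from the claim. Indeed, $\varrho^{-t}\le1/\eps$, so dropping these terms costs at most $\eps$. Each remaining term is a combination of $f(l),\dots,f(l+k)$ whose coefficients have absolute values summing to $1$.

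To prove the claim, let $l$ have offset greater than $4k$. This forces $Q>16k$. Let $l'$ be a complex number within distance $2k$ of the interval $[l,l+k]$, and put $\zeta=\zeta_{l'}$. The real part of $l'$ has offset greater than $k$, so $|\sin\arg\zeta|\ge1/Q$. Also $|\zeta|\le e^{4\pi k/Q}<3$. For real $\lambda$, the point $\zeta\lambda$ lies on the line through $0$ and $\zeta$, and therefore $|1-\zeta\lambda|\ge1/Q$. Every resolvent in \eqref{eq:gf}, including those that define $K_\zeta$, thus has norm at most $Q$ on $L^2(\pi)$, and so has absolute row sums $2^{O(\Lambda)}$. It follows that $f$ is analytic in this region, with entries bounded by some $F=2^{O(\Lambda N)}$ that does not depend on $k$.

By Cauchy's estimate, for $j\le k$ the entries of the $j$-th derivative of $f$ on $[l,l+k]$ are at most $Fj!/(2k)^j\le F2^{-j}$. The $j$-th forward difference $\Delta^jf(l)$ is an average of this derivative, so it obeys the same bound. Since $\mathcal A=\frac12\big((1+\omega)I+\omega\Delta\big)$, the entries of $(\mathcal A^kf)(l)$ are at most
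\[
2^{-k}\sum_{j=0}^k\binom kjF\,2^{-j}=F\,(3/4)^k .
\]
This is at most $\eps^2$ for some $k=O(\Lambda N)$.
\end{proof}

\subsection{Proofs of Lemma \ref{lem:deadline} and Theorem \ref{thm:time}}

For each of the $O(\Lambda)$ windows, we build the tables of Lemma \ref{lem:complex} for the $O(k)$ indices of offset at most $5k$. By Lemma \ref{lem:invert}, we can then compute any entry of any $W_t$ to within $4\eps$ in time $\TO(\gamma)$. This proves Lemma \ref{lem:deadline}.

For Theorem \ref{thm:time}, let the walk on $G$ be absorbed at each step with probability $1/(2T)$, independently of everything else. This chain is reversible with respect to the weighted degrees. Its parameters are polynomial in $mT$, so $\Lambda$ changes only by a constant factor. We query it with deadline $t$, and repeat until the walk is not absorbed. Each attempt succeeds with probability at least $1/2$. Since absorption is independent of the path, the position reported by the successful attempt has the right distribution. \qed

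\section{Generating the first visits}\label{sec:first}

We now apply shortcutting in the way proposed in \cite{KM}, jumping over regions that have been fully explored. As in \cite{MST,Sch}, the regions are clusters in the effective resistance metric. The bound on the number of jumps in Lemma \ref{lem:jumps} is a variant of one in \cite{Sch}. The difference is that we can afford to shortcut every region from each of its vertices, so no conditioning is needed.

Write $w_{uv}$ for the edge weights, $\pi(u)$ for the weighted degree, and $R(u,v)$ for the effective resistance. We use the standard relations between walks and resistances \cite{LP}. For $u\ne v$ we have $1/(mT)\le R(u,v)\le n$, and every hitting time is at most $2mnT$ in expectation. Moreover, the sum of $w_{uv}R(u,v)$ over the edges is $n-1$.

\subsection{The regions and the algorithm}

By Spielman and Srivastava \cite{SS}, in time $\TO(m)$ we can find with high probability a map $\psi:V\to\mathbb R^d$, where $d=O(\Lambda)$, such that for all $u$ and $v$
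\[
\tfrac12R(u,v)\le\|\psi(u)-\psi(v)\|_2^2\le2R(u,v).
\]
For each power of two $\rho$, consider the grid of half-open cubes of side $\rho$, together with its translates by $s\rho/(d+1)$ in every coordinate, for $s=1,\dots,d$. A \emph{cell} of scale $\rho$ is a nonempty set of vertices that is the preimage of a cube in one of these $d+1$ grids. Its \emph{core} consists of those of its vertices that are mapped to distance at least $\rho'=\rho/(2d+2)$ from the boundary of the cube.

Each coordinate of a point is closer than $\rho'$ to a wall in at most one of the grids. Hence every vertex $x$ lies in the core of some cell of scale $\rho$, which we denote by $C_\rho(x)$. This use of shifted grids follows Chan \cite{Chan}. We keep $O(\Lambda)$ consecutive scales, chosen so that all cells of the lowest scale are single vertices and $C_\rho(x)=V$ at the highest.

For every cell other than $V$, we build the data structure of Lemma \ref{lem:deadline} for the walk that is absorbed on leaving the cell. By repeating queries with deadline $4mnT$, we can sample the exit edge and the exit time from any vertex of the cell, in expected time $\HO(1)$. For each cell we also keep a count of its unvisited vertices.

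The algorithm repeats the following \emph{jump} until all vertices have been visited. At the current vertex $x$, it finds the largest scale $\rho$ at which all of $C_\rho(x)$ has been visited, and samples the exit from this cell. It advances the time accordingly. If the exit edge leads to a new vertex, it outputs that vertex, the edge and the time. No first visit is skipped, so the output has exactly the right distribution.

\subsection{The number of jumps}

For a cell $C\neq V$ with a nonempty core, let $h$ be the function that equals $1$ on the core, equals $0$ outside $C$, and is harmonic elsewhere. Its energy is
\[
\operatorname{cap}(C)=\sum_{uv}w_{uv}\big(h(u)-h(v)\big)^2 ,
\]
where the sum is over edges. It is the least energy of any function that is $1$ on the core and $0$ outside $C$.

\begin{lemma}\label{lem:jumps}
The expected number of jumps that use a given cell $C$ of scale $\rho$ is at most $O(\log n)\cdot\big(1+d\rho^2\operatorname{cap}(C)\big)$.
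\end{lemma}

\begin{proof}
Let $U$ be the set of vertices that $\psi$ maps to within $\ell_\infty$-distance $2\rho$ of $\psi(C)$. When a jump from $x$ uses $C$, the cell $C_{2\rho}(x)$ contains an unvisited vertex, and this vertex lies in $U$. For $x\in C$ and $u\in U$ we have $R(x,u)\le18d\rho^2$.

For $y\in C$ put $\mu(y)=\sum_vw_{yv}(h(y)-h(v))$. This is a nonnegative measure of total mass $\operatorname{cap}(C)$. A step from $y\in C$ decreases $h$ by $\mu(y)/\pi(y)$ in expectation, and a jump that uses $C$ takes $h$ from $1$ to $0$. So the sum of $\mu(y)/\pi(y)$ over the steps replaced by such a jump has conditional expectation $1$.

Fix $u\in U$, and suppose that a jump using $C$ is about to start at $x$ while $u$ is unvisited. Let $\mathcal G(x,y)$ be the expected number of visits to $y$ before the walk from $x$ hits $u$. By reversibility,
\[
\frac{\mathcal G(x,y)}{\pi(y)}=\frac{\mathcal G(y,x)}{\pi(x)}\le\frac{\mathcal G(x,x)}{\pi(x)}=R(x,u).
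\]
A jump that starts before $u$ is visited replaces only steps taken before that visit. Hence the expected number of jumps that use $C$, from now until $u$ is visited, is at most
\[
\sum_y\mu(y)\,\frac{\mathcal G(x,y)}{\pi(y)}\le18d\rho^2\operatorname{cap}(C).
\]
Let $b$ be twice this bound, rounded up. Applying Markov's inequality repeatedly, we see that more than $jb$ jumps use $C$ before $u$ is visited with probability at most $2^{-j}$. No jump uses $C$ once all of $U$ has been visited, so a union bound over $u$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:capacity}
For each grid of scale $\rho$, the sum of $\operatorname{cap}(C)$ over its cells is $O(nd^2/\rho^2)$.
\end{lemma}

\begin{proof}
Let $g(v)$ be the distance from $\psi(v)$ to the nearest wall of the grid, divided by $\rho'$ and truncated at $1$. For each cell $C$, the function $g\one_C$ equals $1$ on the core and $0$ outside $C$, so its energy is at least $\operatorname{cap}(C)$. We sum these energies edge by edge.

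If $u$ and $v$ lie in the same cell, the edge $uv$ contributes $w_{uv}(g(u)-g(v))^2$. Otherwise it contributes $w_{uv}(g(u)^2+g(v)^2)$, and a wall separates $\psi(u)$ from $\psi(v)$, so that $g(u)+g(v)\le\|\psi(u)-\psi(v)\|_2/\rho'$. In both cases the contribution is at most $2w_{uv}R(u,v)/\rho'^2$. The total is at most $2(n-1)/\rho'^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}

There are $O(d\Lambda)=\TO(1)$ grids in all, and the cells of each grid partition $V$. The cells therefore have total volume $\TO(m)$, and their data structures are built in time $\HO(m)$. We run each construction with failure probability $\delta$ divided by twice the number of cells, which changes $\Lambda$ by a constant factor.

Each grid has at most $n$ cells. By Lemmas \ref{lem:jumps} and \ref{lem:capacity}, the expected number of jumps is $\TO(1)\cdot(n+nd^3)=\TO(n)$. Conditioned on the past, each jump takes expected time $\HO(1)$. Initializing and updating the counts takes time $\TO(n)$ in total. The whole sequence of first visits is thus generated in expected time $\HO(n)$. \qed

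\end{document}
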